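# Nilpotence, periodicity and thick subcategories for cellular ℂ-motivic spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove nilpotence, periodicity and thick subcategory theorems for finite $p$-complete cellular motivic spectra over $\mathbb C$, at every prime $p$. In particular we compute the Balmer spectrum, including its topology. We also give a criterion for nilpotence in the motivic stable stems and in the Adams–Novikov $E_2$-term.

## 1. Introduction

Fix a prime $p$. Let $S$ be the $p$-complete motivic sphere over $\mathbb C$, and let $\mathcal K$ be the thick subcategory generated by its bigraded suspensions $S^{i,w}$.

### 1.1 Previous results

Classical stable homotopy theory is organized by the theorems of Devinatz, Hopkins and Smith [DHS, HS]. Their obvious analogues fail in $\mathcal K$. The first counterexample is the non-nilpotent Hopf map $\eta$. Andrews and Miller [AM] computed the effect of inverting it, and Bachmann and Hopkins [BH] extended this to other fields.

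Further exotic periodicities were found by Andrews [An], Gheorghe [Gh] and Krause [Kr]. Joachimi [Jo], Hornbostel [Ho] and Stahn [St] obtained partial results on thick ideals and nilpotence. See [Mo] for a survey. To my knowledge the Balmer spectrum of $\mathcal K$ was not known at any prime, even as a set.

More is known over the Steenrod algebra. Palmieri proved a nilpotence theorem and an $F$-isomorphism theorem at $p=2$ [Pa1]. He recently did the same at odd primes [Pa3], using a computation of Burklund, Levy and Pstrągowski. Litterell [Li] classified the thick subcategories at $p=2$.

### 1.2 Notation

Let $P=\mathbb F_p[\xi_1,\xi_2,\dots]$, with $|\xi_n|=2(p^n-1)$. Then $G=\operatorname{Spec}P$ is the group of automorphisms $x+\sum\xi_nx^{p^n}$ of the additive formal group. Let $D\subset G$ be the normal subgroup defined by $\xi_n^{p^n}=0$ for all $n$, and put
$$\mathcal H=H^{*,*}(D;\mathbb F_p)/\text{nilpotents}.$$
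An ideal of $\mathcal H$ is *invariant* if it is bihomogeneous and $G$-stable. Let $\mathcal X$ be the space of invariant prime ideals. A closed subset of $\mathcal X$ is *finitely defined* if it is the zero set of a finitely generated invariant ideal.

At $p=2$, $\mathcal H$ is $F$-isomorphic to $\mathbb F_2[h_{t,s}:0\le s<t]/(h_{t,s}h_{v,u}:u\ge t)$ [Pa1]. At any prime it can be described by infinitesimal one-parameter subgroups [SFB].

For an affine group scheme $H$, let $D^b(H)$ be the bounded derived category of finite-dimensional representations. For $X\in\mathcal K$, the cofibre $X/\tau$ determines a perfect complex $\mathcal FX$ on the moduli stack $\mathcal M$ of formal groups over $\mathbb Z_p$ (see §5). Define tensor functors as follows.

- $\Phi_{-1}X$ is the Betti realization $\operatorname{Re}X$.
- $\Phi_0X$ is the fibre of $\mathcal FX$ at the additive group over $\mathbb Q_p$.
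- For $1\le n<\infty$, $\Phi_nX$ is the fibre at the Honda group of height $n$ over $\overline{\mathbb F}_p$. If $p-1$ divides $n$, this group has an automorphism of order $p$, and we regard $\Phi_nX$ as an object of $D^b(C_p)$.
- $\Phi_\infty X\in D^b(D)$ is the fibre at the additive group over $\mathbb F_p$.

Let $J(X)\subset\mathcal H$ be the ideal of classes acting nilpotently on $\Phi_\infty X$, and let $Y(X)\subset\mathcal X$ be its zero set. We name points of the Balmer spectrum by saying when they lie in the support of $X$.

| Point | Lies in $\operatorname{supp}X$ when |
|---|---|
| $\mathbf t_n$, $0\le n\le\infty$ | $K(n)_*\operatorname{Re}X\ne0$ |
| $\mathbf a_n$, $0\le n<\infty$ | $\Phi_nX\neq0$ |
| $\mathbf c_m$, $m\ge1$ | $\Phi_{m(p-1)}X$ is not perfect over $\overline{\mathbb F}_p[C_p]$ |
| $\mathfrak p\in\mathcal X$ | $\mathfrak p\in Y(X)$ |

Write $\mathbf a_\infty$ for the closed point of $\mathcal X$. Write $\mathbf b_m\in\mathcal X$ for the point that detects non-perfectness over the subgroup $\{x+\epsilon x^{p^m}:\epsilon^p=0\}\cong\alpha_p$.

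### 1.3 Results

**Theorem A (nilpotence).** A map $f$ in $\mathcal K$ is $\otimes$-nilpotent if and only if $\Phi_nf$ is $\otimes$-nilpotent for all $-1\le n\le\infty$. A self-map is nilpotent if and only if all its images under the $\Phi_n$ are nilpotent.

For $X\ne0$, let $t(X)$ be the chromatic type of $\operatorname{Re}X$, with $t(X)=\infty$ if $\operatorname{Re}X=0$. Let $a(X)$ be the least $n$ with $\mathbf a_n\in\operatorname{supp}X$, and let $c(X)$ be the least $m$ with $\mathbf c_m\in\operatorname{supp}X$. We will see that $a(X)$ and $c(X)$ are finite. Write $\langle X\rangle$ for the thick ideal generated by $X$.

**Theorem B (thick subcategories).**

1. The table lists each point of $\operatorname{Spc}\mathcal K$ exactly once. The space $\mathcal X$ is a closed subspace, and
$$\overline{\{\mathbf t_n\}}=\{\mathbf t_i,\mathbf a_i:n\le i\le\infty\},\qquad\overline{\{\mathbf a_n\}}=\{\mathbf a_i:n\le i\le\infty\},$$
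$$\overline{\{\mathbf c_m\}}=\{\mathbf c_j,\mathbf b_j:j\ge m\}\cup\{\mathbf a_i:m(p-1)\le i\le\infty\}.$$
2. For nonzero $X$ and $X'$, we have $X'\in\langle X\rangle$ if and only if
$$t(X')\ge t(X),\quad a(X')\ge a(X),\quad c(X')\ge c(X),\quad Y(X')\subset Y(X).$$
3. A quadruple $(t,a,c,Y)$, with $a\ge0$ and $c\ge1$ finite, is realized by a nonzero object if and only if $Y$ is finitely defined and
$$a\le t,\qquad a\le c(p-1),\qquad\mathbf b_c\in Y.$$

**Theorem C (exotic periodicity).** Let $X\in\mathcal K$ and $y\in\mathcal H^{s,u}$ with $s>0$. The following are equivalent.

1. The class $y$ is $G$-invariant modulo $J(X)$.
2. For some power $q$ of $p$ there is a map $f:\Sigma^{q(u-s),\,qu/2}X\to X$ such that $\Phi_\infty f$ is multiplication by a representative of $y^q$.

Call a map of graded rings *$F$-surjective* if every homogeneous element of the target has a $p^j$-th power in the image. Call it an *$F$-isomorphism* if, in addition, the homogeneous elements of its kernel are nilpotent. Let $\operatorname{Ext}^{s,u}$ denote the Adams–Novikov $E_2$-term of the sphere.

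**Theorem D (the motivic Nishida theorem).**

1. The map $\pi_{>0,*}S\to\operatorname{Ext}^{>0,*}$ is an $F$-isomorphism, and $\operatorname{Ext}^{>0,*}\to(\mathcal H^{>0,*})^G$ is $F$-surjective.
2. A homogeneous element of $\pi_{>0,*}S$ or $\operatorname{Ext}^{>0,*}$ is nilpotent if and only if its images under the two functors $\Phi_{p-1}$ and $\Phi_\infty$ are nilpotent.
3. At $p=2$, both rings map by $F$-isomorphisms to
$$(\mathcal H^{>0,*})^G\times_{\mathbb F_2[\alpha_1]}\alpha_1\mathbb F_2[\alpha_1,v_1].$$
The maps to $\mathbb F_2[\alpha_1]$ are restriction to $\{x+\epsilon x^2\}$ and $v_1\mapsto0$.

The second factor in (3) is the part seen by the localization of [AM].

The proofs begin with an extension of Quillen's detection theorem to infinite group schemes.

**Theorem E.** Let $U$ be a unipotent affine group scheme, not necessarily of finite type, over a field $k$ of characteristic $p$. Suppose that a map $f$ in $D^b(U)$ is not $\otimes$-nilpotent. Then there are a field $K\supset k$ and a closed subgroup $H\subset U_K$ such that $H$ embeds in a product of copies of $\mathbb G_a$ and $f|_H$ is not $\otimes$-nilpotent.

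Theorems A–E are the new results. Along the way we give independent proofs of Palmieri's nilpotence theorem for $P$ (Corollary 4.2) and of Litterell's theorem (the case $p=2$ of Theorem 4.5). Theorem 4.5 is new for odd $p$.

## 2. Tools

Our tensor categories are rigid stable symmetric monoidal $\infty$-categories. A map $f$ is *$\otimes$-nilpotent on $Z$* if $f^{\otimes n}\otimes Z=0$ for some $n$. Such objects $Z$ form a thick ideal. By duality we may assume that the source of $f$ is $\mathbf 1$. A $\otimes$-nilpotent self-map, or homotopy class of a ring object, is nilpotent.

We use the following results.

**(T1)** We have $X'\in\langle X\rangle$ if and only if $\operatorname{supp}X'\subset\operatorname{supp}X$. The supports of objects are exactly the constructible subsets closed under specialization [Ba1].

**(T2)** A tensor functor that detects $\otimes$-nilpotence is surjective on spectra [Ba3].

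**(T3)** The functor $\operatorname{Spc}$ takes filtered colimits to limits [Ga].

**(T4)** For a finite group scheme $H$, the space $\operatorname{Spc}D^b(H)$ is the homogeneous spectrum of $H^*(H)$. The support of an object is the zero set of the classes acting nilpotently on it [FP, BIKP, Ba2]. The ring $H^*(H)$ is finitely generated, and the cohomology of a subgroup is finite over it [FS].

**(T5)** If the cofibre of $\kappa:I\to\mathbf 1$ has a right unital multiplication, then the cofibre $\mathbf 1/\kappa^N$ of $\kappa^{\otimes N}$ is an $\mathbb E_n$-algebra for $N>n$ [Bu].

We apply (T5) to the fibre $\kappa_X$ of $\mathbf 1\to X\otimes X^\vee$. Since $\kappa_X\otimes X=0$, the algebra $R=\mathbf 1/\kappa_X^N$ has the property that $X\to R\otimes X$ splits. Also $\langle R\rangle=\langle X\rangle$.

**(T6)** If $\dim V=N$, the Steinberg module $\operatorname{St}_r(V)$ is the simple $GL(V)$-module of highest weight $(p^r-1)(N-1,\dots,1,0)$. It is projective over the Frobenius kernel $GL(V)_{(r)}$, and hence over its subgroups [Ja, II.10.2]. It is a tilting module with $p$-regular highest weight, so it has the form $eV^{\otimes k}$ for an idempotent $e\in\mathbb F_p[\Sigma_k]$ [Ma].

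## 3. Proof of Theorem E

The outline is that of Serre and Quillen–Venkov, as adapted to infinitesimal groups in [SFB]. Lemma 3.1, which is modelled on Step II of [DHS], lets us pass to subgroups of infinite index.

Let $H$ be unipotent over a field $K$, and let $f:\mathbf 1\to W$ be a map in $D^b(H)$. The space $L=H^1(H)$ consists of the homomorphisms $H\to\mathbb G_a$. Write $F\phi$ for the $p$-th power of the function $\phi\in L$.

Let $b(\phi)\in H^2(H)$ be $\beta\mathcal P^0\phi$ if $p$ is odd, and the cup square of $\phi$ if $p=2$. The map $b$ is additive, and $b(c\phi)=c^pb(\phi)$.

For a finite list $z$ in $H^2(H)$, let $\operatorname{Kos}(z)$ be the tensor product of the cones of its members. Every element of the ideal $(z)$ acts nilpotently on it.

**Lemma 3.1.** If $f|_{\ker\phi}$ is $\otimes$-nilpotent, then for some $r$ the map $f$ is $\otimes$-nilpotent on $\operatorname{Kos}(b(\phi),\dots,b(F^{r-1}\phi))$.

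*Proof.* Let $Q_r\subset K[t]=\mathcal O(\mathbb G_a)$ consist of the polynomials of degree less than $p^r$. Let $\iota_r$ be the fibre of $K\to Q_r$.

The $H$-module $\mathcal O(H/\ker\phi)$ is either some $Q_r$ or the union of all of them. By Shapiro's lemma, some $f^{\otimes n}$ vanishes in $H^0(H;W^{\otimes n}\otimes Q_r)$ for some $r$. It therefore factors through $W^{\otimes n}\otimes\iota_r$.

We claim that $\iota_r$ is $\otimes$-nilpotent on $Q_r$. This is a statement about $\mathbb G_a$ alone, so we may use the grading in which $t$ has weight one. The map $\iota_r^{\otimes m}\otimes Q_r$ is a weight zero element of
$$\operatorname{Ext}^m_{\mathbb G_a}\big((Q_r/K)^{\otimes m}\otimes Q_r,\ Q_r\big).$$
Since $Q_r$ is the regular representation of $\mathbb G_{a(r)}$, the group $H^m(\mathbb G_a;Q_r)=H^m(\mathbb G_a/\mathbb G_{a(r)};K)$ lies in weights at least $mp^r$. The first argument of Ext has weights at most $(m+1)(p^r-1)$. So the element vanishes for $m=p^r$. Hence $f$ is $\otimes$-nilpotent on $Q_r$.

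Up to a unit, $b(t)$ is the class of the extension $0\to K\to Q_1\xrightarrow{d/dt}Q_1\to K\to0$. So its cone lies in $\langle Q_1\rangle$. Since $Q_r$ is the tensor product of the Frobenius twists $Q_1^{(i)}$ for $0\le i<r$, the Koszul object lies in $\langle Q_r\rangle$. ∎

Call a subspace $V\subset H^2(H)$ *admissible* if $f$ is not $\otimes$-nilpotent on $\operatorname{Kos}(z)$ for any finite list $z$ in $V$. It suffices to test lists from a spanning set. So admissibility is preserved by field extensions and increasing unions.

**Lemma 3.2.** Suppose that $f$ is not $\otimes$-nilpotent. After a field extension, there is a linear form $\ell$ on $H^2(H)$ with admissible kernel, such that every homogeneous polynomial relation among classes $z_i\in H^2(H)$ also holds among the scalars $\ell(z_i)$.

*Proof.* Let $V$ be admissible and let $u,v\in H^2(H)$. We claim that, after a field extension, $V+K(\alpha u+\beta v)$ is admissible for some $(\alpha,\beta)\ne(0,0)$. Suppose not, and take $K$ algebraically closed.

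For a list $z$ in $V$ and $Z=\operatorname{Kos}(z)$, put
$$N_z=\operatorname{colim}_nH^*(H;Z\otimes Z^\vee\otimes W^{\otimes n}).$$
The class $1\in N_z$ of the identity is nonzero, by admissibility. If $f$ is $\otimes$-nilpotent on $\operatorname{Kos}(z,w)$, then $w$ acts invertibly on $N_z$.

Thus, for large $z$, the class $v$ is invertible on $N_z$, and $u-sv$ is invertible on $N_z\otimes K(s)$, where $s$ is transcendental. Regard $N_z$ as a $K[x]$-module with $x=u/v$. The cokernel of $x-s$ on $N_z\otimes K(s)$ is $N_z\otimes_{K[x]}K(x)$. So $N_z$ is torsion, and $1$ is killed by a product of nonzero linear forms in $u$ and $v$.

This remains true when $z$ is enlarged. But for large $z$ each of these forms is invertible on $N_z$. This contradiction proves the claim.

Start with $V=0$, and apply the claim transfinitely to all pairs from a basis of $H^2(H)$. We obtain an admissible $V$ of codimension at most one. If $H^2(H)$ is itself admissible, take $\ell=0$. Otherwise take $\ell$ with kernel $V$, and choose $v$ with $\ell(v)=1$. A relation violated by $\ell$ would put a power of $v$ in the ideal $(V)$, which would make $H^2(H)$ admissible. ∎

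*Proof of Theorem E.* Call a pair $(K,H\subset U_K)$ *good* if $f|_H$ is not $\otimes$-nilpotent. Cohomology commutes with filtered colimits of Hopf algebras. So a chain of good pairs, with increasing fields and decreasing subgroups, has a good limit.

Well-order the finite type quotients of $U$. For each in turn, pass to a smaller good pair whose image in that quotient cannot be decreased further. This is possible because the quotient is noetherian. We end with a good pair $(K,H)$ such that no proper subgroup of $H$, over any extension field, is good.

Enlarge $K$ so that it is algebraically closed and Lemma 3.2 provides $\ell$. Define linear forms on $L$ by
$$c_i(\phi)=\ell\big(b(F^i\phi)\big)^{1/p^{i+1}}\qquad(i\ge0).$$
By minimality and Lemma 3.1, $\bigcap_i\ker c_i=0$.

Let $\bar H=H/N$ be the quotient whose coordinate ring is generated by $L$. We must show that $N=1$. Otherwise $H^1(N)^{\bar H}\ne0$ by unipotence. Since $H^1(\bar H)=H^1(H)$, the five-term sequence then gives a nonzero $z\in H^2(\bar H)$ that vanishes on $H$.

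The group $\bar H$ is a limit of finite products of the groups $\mathbb G_a$, $\mathbb G_{a(r)}$ and $\mathbb Z/p$ [DG, IV §3]. Hence we can write
$$z=\sum_l\phi_l\psi_l+b(\chi),\qquad\phi_l,\psi_l,\chi\in L.$$

We now use Steenrod operations [May]. For odd $p$, the nonzero operations on $\phi$ are $\mathcal P^0\phi=F\phi$ and $\beta\mathcal P^0\phi=b(\phi)$. Those on $b(\phi)$ are $\mathcal P^0b(\phi)=b(F\phi)$ and $\mathcal P^1b(\phi)=b(\phi)^p$.

For $j\ge1$, apply $\beta\mathcal P^{p^{j-1}}\mathcal P^{p^{j-2}}\cdots\mathcal P^1\beta\mathcal P^0$ to $z$. For $p=2$, apply $\mathrm{Sq}^{2^{j-1}}\cdots\mathrm{Sq}^2\mathrm{Sq}^1$ and then square. In both cases the Cartan formula gives
$$\sum_l\Big(b(\phi_l)^{p^j}b(F^j\psi_l)-b(\psi_l)^{p^j}b(F^j\phi_l)\Big)=0\quad\text{in }H^*(H).$$
Applying $\ell$ shows that $c_0\wedge c_j$ vanishes on $\omega=\sum\phi_l\wedge\psi_l\in\Lambda^2L$. Starting instead from the $i$-th Frobenius twist of $z$ shows that $c_i\wedge c_{i+j}$ vanishes on $\omega$. The $c_i$ separate points, so $\omega=0$.

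Thus $z=b(\chi')$ for some $\chi'\in L$. All the classes $b(F^i\chi')$ then vanish on $H$, so $c_i(\chi')=0$ for all $i$. Hence $\chi'=0$ and $z=0$, a contradiction. ∎

## 4. Infinite height

Let $\mathcal K_\infty$ be the bounded derived category of finite-dimensional, evenly graded $P$-comodules. Let $D_n$ be the finite quotient of $D$ with coordinates $\xi_1,\dots,\xi_n$.

### 4.1 Detection on $D$

**Proposition 4.1.** A commutative closed subgroup $H\subset G_K$ killed by $p$ lies in $D_K$.

*Proof.* Let $a_i\in\mathcal O(H)$ be the image of $\xi_i$. Write the tautological point as $1+\theta$, with $\theta=\sum_{i\ge1}a_iF^i$, in the twisted power series ring where $Fa=a^pF$. Then $\theta^p=0$. Over a field that ring is a domain, so all the $a_i$ are nilpotent. Let $h_i$ be the least $h\ge0$ with $a_i^{p^h}=0$. We must show that $h_i\le i$, and we may assume $\theta\neq0$.

Filter the nilradical by the subspaces $\{a:a^{p^h}=0\}$, and choose a linear splitting, which grades it by $h$. Commutativity says that each tensor
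$$\Theta_N=\sum_{i+j=N}a_i\otimes a_j^{p^i}$$
is symmetric. Let $\Sigma$ be the set of triples $(u,v,N)$ such that $\Theta_N$ has a nonzero component of bidegree $(u,v)$. It is stable under exchanging $u$ and $v$.

The term $(i,j)$ is nonzero exactly when $h_i>0$ and $h_j>i$. It then has a nonzero top component of bidegree $(h_i,h_j-i)$, and its other components have coordinatewise smaller bidegrees.

*Step 1: $h_n=o(n)$.* Let $m$ be least with $h_m>0$, and put $g_n=\max_{j\le n}h_j$. We may assume that $g_n$ is unbounded. Call $n$ a record if $h_n>\max(g_{n-1},m)$.

For a record $n$, the term $(m,n)$ is the only term of $\Theta_{m+n}$ that reaches second degree $h_n-m$. By symmetry, there is a nonzero term $(i,j)$ with $i+j=m+n$ and $h_i\ge h_n-m$. Since $j+h_j>n$, we have $j\to\infty$ as $n\to\infty$, and so $n-i\to\infty$.

Thus, for each $C$, the inequality $g_n\le g_{n-C}+m$ holds for all large records. By comparison with the preceding record, it holds for all large $n$. So $\limsup g_n/n\le m/C$ for every $C$.

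*Step 2.* For $\mu>0$, let $M(\mu)$ be the set of indices with $h_i>0$ that maximize $h_i-\mu i$. By Step 1 it is finite and nonempty. If $\mu<\mu'$, every element of $M(\mu)$ is at least every element of $M(\mu')$.

Suppose the proposition fails. Then $n=\min M(1)$ satisfies $h_n>n$. Fix $0<c\le1$. For $i\in M(c+1)$ and $j\in M(c)$ we have $i\le n\le j$, and therefore $h_j\ge h_n>i$. So the term $(i,j)$ is nonzero.

On the top component of any term $(i,j)$, the function $u+v-cN$ takes the value $(h_i-(c+1)i)+(h_j-cj)$. The points
$$(h_i,\ h_j-i,\ i+j),\qquad(i,j)\in M(c+1)\times M(c),$$
are distinct, so no cancellation occurs among them. They therefore form the subset of $\Sigma$ on which $u+v-cN$ is maximal. This subset is symmetric.

Let $i^-\le i^+$ and $j^-\le j^+$ be the extreme elements of $M(c+1)$ and $M(c)$. On our subset, $u-v=\text{const}+(c+2)i-cj$.

The points $(i^-,j^-)$ and $(i^+,j^+)$ are the unique ones with extreme $N$. So they are fixed by the symmetry, which gives $(c+2)(i^+-i^-)=c(j^+-j^-)$. The points $(i^+,j^-)$ and $(i^-,j^+)$ are the unique ones with extreme $u-v$. So they are exchanged, which gives $i^+-i^-=j^+-j^-$. Both differences therefore vanish.

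Hence $M(\mu)$ is a singleton for all $\mu\in(0,2]$. Locally in $\mu$ only finitely many indices compete, so this singleton is constant. Taking $c=1$, the point $(h_n,h_n-n,2n)$ is symmetric. This is absurd. ∎

Forgetting the grading and extending the field are faithful operations. So Theorem E gives the following.

**Corollary 4.2** (Palmieri)**.** Restriction $\mathcal K_\infty\to D^b(D)$ detects $\otimes$-nilpotence.

### 4.2 Lifting invariant classes

Put $\Lambda=\mathcal O(G/D)=\mathbb F_p[\xi_1^p,\xi_2^{p^2},\dots]$. Let $I$ be the fibre of $\mathbb F_p\to\Lambda$, and put $T^a(M)=H^{*,*}(P;I^{\otimes a}\otimes M)$. This tower gives the Cartan–Eilenberg spectral sequence [Pa2, §1.4]
$$E_2^{a,b}=H^a(\Lambda;H^b(D;M))\Longrightarrow H^{a+b}(P;M).$$

**Lemma 4.3.** For $M\in\mathcal K_\infty$ and $c>0$ there are $r$ and $d$ such that, for all $a$, the map $T^{a+r}(M)\to T^a(M)$ vanishes in internal degrees less than $ca-d$.

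*Proof.* Fix $c$. As in [HPS], the objects with this property form a thick subcategory: in a cofibre sequence the values of $r$ add. The subcategory is closed under internal shifts, so it is an ideal. By Corollary 4.2 and (T2), any nonzero finite $\Lambda$-comodule has full support. So it suffices to find one such comodule $Q$ with the property.

Let $\bar\Lambda$ be the image of $\Lambda$ in the finite Hopf algebra $P/(\xi_1^{p^n},\xi_2^{p^{n-1}},\dots,\xi_n^p,\xi_{n+1},\dots)$. For large $n$, the quotient $(\Lambda\,\square_{\bar\Lambda}\,\mathbb F_p)/\mathbb F_p$ lies in degrees at least $c$. Choose a finite $\Lambda$-comodule $V$ on which $\operatorname{Spec}\bar\Lambda$ acts faithfully. By (T6), $Q=\operatorname{St}_e(V)$ is injective over $\bar\Lambda$ for large $e$.

Dimension shifting along $\mathbb F_p\to\Lambda\,\square_{\bar\Lambda}\,\mathbb F_p$ shows that $E_2^{a,*}(Q)$ vanishes in degrees less than $ca-d$, where $-d$ is the bottom degree of $Q$. In that range, an element in the image of $T^{a+1}(Q)\to T^a(Q)$ therefore lifts to every $T^{a'}(Q)$ with $a'>a$. In a fixed cohomological degree these groups vanish for large $a'$. So $r=1$ works. ∎

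**Proposition 4.4.** Let $R$ be an $\mathbb E_{p+1}$-algebra in $\mathcal K_\infty$, and let $y\in H^{s,u}(D;R)$ be invariant, with $s$ even. Then $y^{p^j}$ lifts to $H^*(P;R)$ for large $j$.

*Proof.* The spectral sequence also comes from the filtered $\mathbb E_{p+1}$-algebra
$$A_q=R\Gamma\big(\Lambda;\tau^{\le q}R\Gamma(D;R)\big).$$
The differentials $d_2,\dots,d_r$ vanish on $y$ exactly when $y$ lifts to $A_s/A_{s-r}$. We claim that $y^p$ then lifts to $A_{ps}/A_{ps-pr}$. This is a form of Kudo's transgression argument.

Regard filtered complexes as graded dg $\mathbb F_p[\lambda]$-modules. The lift of $y$ is a map to $A$ from the module $C$ with basis $y,z$ and differential $dy=\lambda^rz$. Let $\mathcal W$ be the chain complex of the space of ordered configurations of $p$ points in $\mathbb R^{p+1}$. This space is $(p-1)$-connected, and $C_p$ acts freely on it. The algebra structure gives a map $\mathcal W\otimes_{C_p}C^{\otimes p}\to A$.

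Write $\lambda^r\partial$ for the differential of $C^{\otimes p}$, and let $C(i)$ be the $\mathbb F_p$-span of the words with $i$ letters $z$. Starting from $w_0=\mathrm{pt}\otimes y^{\otimes p}$, we choose $w_i\in\mathcal W_i\otimes_{C_p}C(i)$, for $0<i<p$, whose boundary in $\mathcal W$ cancels $\partial w_{i-1}$.

For $i=1$ the obstruction is $p[zy^{p-1}]=0$. For $1<i<p$ it lies in $H_{i-1}(\mathcal W\otimes_{C_p}C(i))$, which vanishes because $C(i)$ is free over $C_p$. The boundary of $\sum\lambda^{ri}w_i$ is divisible by $\lambda^{rp}$. This proves the claim.

By induction, starting from $r=1$, the differentials $d_2,\dots,d_{p^j}$ vanish on $y^{p^j}$. So the obstruction in $T^1(R)$ to lifting $y^{p^j}$ comes from $T^{p^j+1}(R)$. Its internal degree is $p^ju$. Lemma 4.3 with $c>u$ shows that it vanishes for large $j$. ∎

**Theorem 4.5.** We have $\operatorname{Spc}\mathcal K_\infty=\mathcal X$, and the support of $M$ is $Y(M)$. The sets that occur as supports are exactly the finitely defined closed sets.

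*Proof.* By (T3) and (T4), $\operatorname{Spc}D^b(D)$ is the space of primes of $\mathcal H$ that are homogeneous for the cohomological degree. The support of $M|_D$ is the zero set of $J(M)$, and it is cut out by finitely many elements.

The kernel of $H^*(D)\to H^*(D;M\otimes M^\vee)$ is bihomogeneous and $G$-stable. Since $G$ is geometrically reduced, $J(M)$ is invariant. Each element lies in a finite subcomodule, so $Y(M)$ is finitely defined.

The largest invariant ideal $\mathfrak p^*$ in a homogeneous prime $\mathfrak p$ is the kernel of $\mathcal H\to\mathcal H/\mathfrak p\otimes\mathcal O(G\rtimes\mathbb G_m)$. So it is prime. It contains $J(M)$ if and only if $\mathfrak p$ does. By Corollary 4.2 and (T2), the map $\mathcal X\to\operatorname{Spc}\mathcal K_\infty$ is therefore surjective.

Finitely defined closed sets separate the points of $\mathcal X$ and generate its topology. It remains to realize them. Using tensor products, and squaring when $p=2$, we reduce to the zero set of a finite subcomodule of $H^s(D)$ with $s$ even. Choose a basis $y_1,\dots,y_n$ ordered by internal degree, so that each element is invariant modulo the previous ones.

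Suppose the zero set of $y_1,\dots,y_i$ is a support. By (T5) it is the support of an $\mathbb E_{p+1}$-algebra $R$. The classes $y_1,\dots,y_i$ are nilpotent in $H^*(D;R)$, so some $y_{i+1}^{p^j}$ is invariant there. By Proposition 4.4, a further power lifts to a class $g\in H^*(P;R)$. The support of $R/g$ is the zero set of $y_1,\dots,y_{i+1}$. ∎

## 5. The nilpotence theorem and the points

We use the following standard facts [DI, HKO, GWX, Ps]. All coefficients are extended to $\mathbb Z_p$, and $\tau\in\pi_{0,-1}S$.

**(M1)** For $X\in\mathcal K$, realization gives $\pi_{*,*}X[\tau^{-1}]\cong(\pi_*\operatorname{Re}X)[\tau^{\pm1}]$.

**(M2)** $S/\tau$ is a commutative algebra. There is a fully faithful tensor functor $\mathcal F$ from its finite cellular modules to $\operatorname{Perf}(\mathcal M)$, and
$$\pi_{u-s,u/2}(X/\tau)=\operatorname{Ext}^{s,u}_{BP_*BP}(BP_*,\mathcal FX).$$

**(M3)** We have $BPGL_{*,*}=BP_*[\tau]$. The group $BPGL_{*,*}(X/\tau)$ is the homology of $\mathcal FX$, and $BPGL_{*,*}X[\tau^{-1}]=(BP_*\operatorname{Re}X)[\tau^{\pm1}]$.

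Put $B_{-1}=S$, $v_{-1}=\tau$ and $v_0=p$. For $n\ge0$, let $B_n$ be the commutative $S/\tau$-algebra corresponding to $BP_*/(v_0,\dots,v_{n-1})$. Thus $B_{n+1}=B_n/v_n$.

Let $\mathcal K_n$ be the category of compact $B_n$-modules in $\operatorname{Ind}\mathcal K$. Since $BP_*BP/(v_0,v_1,\dots)=P$, the colimit of the $\mathcal K_n$ is $\mathcal K_\infty$. The functor $\Phi_i$ factors through $\mathcal K_n$ for $n\le i$. We say that the points defined using $\Phi_i$ have *height $i$*.

A formal group of finite height in characteristic $p$, with an automorphism $\zeta$ of order $p$, is a formal $\mathbb Z_p[\zeta]$-module. If its module height is $m$, then its height is $m(p-1)$, and $\zeta(x)=x+ax^{p^m}+\cdots$ with $a\ne0$. Over an algebraically closed field there is exactly one such module for each $m$, up to isomorphism [Dr]. So all such pairs define the same point $\mathbf c_m$.

**Lemma 5.1.** For $-1\le n\le l<\infty$, the functors $\Phi_i$ for $n\le i<l$, together with base change to $B_l$, jointly detect $\otimes$-nilpotence in $\mathcal K_n$.

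*Proof.* Let $f:\mathbf 1\to W$ be a map, and put $T=\operatorname{colim}W^{\otimes j}$. It suffices to show that $T\otimes B_i[v_i^{-1}]=0$ whenever $\Phi_if$ is $\otimes$-nilpotent. Descending induction on $i$ then gives $T=0$.

For $i=-1$ this is (M1). For $i=0$ it holds because $\mathcal M_{\mathbb Q_p}=B\mathbb G_m$.

For $i\ge1$, the height $i$ stratum of $\mathcal M$ over $\overline{\mathbb F}_p$ is the classifying stack of the Morava stabilizer group. Restriction to its Sylow pro-$p$ subgroup is faithful, by transfer. Apply Theorem E to that subgroup. An abelian group of exponent $p$ in a division algebra has order at most $p$. By the uniqueness just recalled, $\Phi_i$ accounts for all such subgroups. So some $f^{\otimes j}$ vanishes over $B_i[v_i^{-1}]$, as required. ∎

*Proof of Theorem A.* If $\Phi_\infty f$ is $\otimes$-nilpotent, then so is the image of $f$ in $\mathcal K_\infty$, by Corollary 4.2. The same therefore holds in some $\mathcal K_l$, and Lemma 5.1 applies.

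For a self-map, the same argument shows that it is nilpotent in some $\mathcal K_l$. A single iterate then vanishes under the finitely many functors of Lemma 5.1. That iterate is $\otimes$-nilpotent, and hence nilpotent. ∎

**Corollary 5.2.** Every prime of $\mathcal K_n$ is given by a point of the table of height at least $n$.

*Proof.* The spectra of the targets of the $\Phi_i$, for finite $i$, give the points $\mathbf t$ (by [HS]), $\mathbf a$ and $\mathbf c$. By Lemma 5.1 and (T2), any other prime has a nonempty preimage in each $\operatorname{Spc}\mathcal K_l$. These preimages are compact Hausdorff in the constructible topology. By (T3), the prime comes from $\operatorname{Spc}\mathcal K_\infty=\mathcal X$. ∎

**Lemma 5.3.** Let $B=B_n$ with $0\le n<\infty$.

1. For $M\in\mathcal K_n$, the underlying object of $\mathcal K$ is supported at the same points as $M$.
2. For any ring object $R$, the kernel of $\pi_{*,*}(B\otimes B\otimes R)\to\pi_{*,*}(B\otimes R)$ is nilpotent. If $n\ge1$, this also holds in $\mathcal K_1$.

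*Proof.* The spheres $S^{2w,w}$ generate the connective part of a $t$-structure on $\operatorname{Ind}\mathcal K$, compatible with $\otimes$. An object is coconnective when $\pi_{i,w}$ vanishes for $i>2w$.

By (M2), $B$ is coconnective. By its cell structure, the cofibre of $S\to B$ is $1$-connective. Also $B\otimes B$ is built from finitely many shifts of $B$. So $B\otimes B$ is a bounded connective algebra whose $0$-truncation is $B$. The same holds for $B\otimes_{B_1}B$. Multiplicativity of the Postnikov filtration gives (2).

The Postnikov layers of $B\otimes B$ are bimodules obtained from $B$-modules by restriction along the multiplication. So the free module $B\otimes M=(B\otimes B)\otimes_BM$ lies in the localizing ideal generated by $M$. Conversely, the bar resolution puts $M$ in the localizing ideal generated by $B\otimes M$. Both objects are compact, so they generate the same thick ideal of $\mathcal K_n$. This proves (1) at heights at least $n$. At lower heights $B$ itself vanishes. ∎

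Every object of $\mathcal K_\infty$ comes from some $\mathcal K_n$. So Theorem 4.5 and Lemma 5.3 give the following.

**Corollary 5.4.** Every finitely defined closed subset of $\mathcal X$ is $Y(X)$ for some $X\in\mathcal K$ with $\operatorname{Re}X=0$. Hence $\mathcal X$ is homeomorphic to the closed subspace $\bigcap_n\operatorname{supp}B_n$ of $\operatorname{Spc}\mathcal K$.

## 6. The topology

Write $x\rightsquigarrow y$ if every support containing $x$ contains $y$.

We first identify the points given by subgroups $\alpha_p\subset G_K$, for $K$ algebraically closed. Such a subgroup lies in the Frobenius kernel $G_{(1)}=\prod\alpha_p$. So it has the form $\{1+\epsilon\theta\}$, where $\theta=cF^mg$ with $c\in K^\times$ and $g\in G(K)$. Since $F\epsilon=0$, we have
$$g^{-1}(1+\epsilon cF^m)g=1+\epsilon\theta.$$
The subgroup therefore defines the point $\mathbf b_m$, where $\xi_m$ is its first nonzero coordinate.

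**Lemma 6.1.** For all finite $n\geq 0$ and $m\ge1$,
$$\mathbf t_n\rightsquigarrow\mathbf t_{n+1},\,\mathbf t_\infty,\,\mathbf a_n;\qquad\mathbf a_n\rightsquigarrow\mathbf a_{n+1},\,\mathbf a_\infty;\qquad\mathbf t_\infty\rightsquigarrow\mathbf a_\infty;\qquad\mathbf c_m\rightsquigarrow\mathbf a_{m(p-1)},\,\mathbf c_{m+1},\,\mathbf b_m.$$

*Proof.* The relations among the $\mathbf t_n$ are classical. Those among the $\mathbf a_n$ hold because a perfect complex on $\operatorname{Spec}BP_*$ has closed support.

Suppose $\Phi_nX=0$. Then $\mathcal FX$ vanishes at all heights at most $n$, so $v_n^{-1}\mathcal FX=0$. By (M3), $\tau$ acts invertibly on $v_n^{-1}BPGL_{*,*}X$. This module is bounded below in the degree $i-2w$, which $\tau$ raises. So it is zero, and $v_n^{-1}BP_*\operatorname{Re}X=0$. Thus $\mathbf t_n\rightsquigarrow\mathbf a_n$. A nonzero finite spectrum has finite type, so $\mathbf t_\infty\rightsquigarrow\mathbf a_\infty$.

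The relation $\mathbf c_m\rightsquigarrow\mathbf a_{m(p-1)}$ is clear.

For the remaining relations, let a finite flat group scheme $C$ act on a formal group over $\mathcal O=\overline{\mathbb F}_p[[\lambda]]$. Then $\mathcal FX$ gives a bounded complex of finitely generated $\mathcal OC$-modules. Suppose its special fibre is perfect over the group algebra. Then its minimal resolution is finite, so its generic fibre is also perfect. Thus the point defined by the generic fibre specializes to the point defined by the special fibre.

The formal $\mathbb Z_p[\zeta]$-module of module height $m+1$ has a deformation over $\mathcal O$ of generic module height $m$ [Dr]. Taking $C=C_p$ gives $\mathbf c_m\rightsquigarrow\mathbf c_{m+1}$.

Finally, rescale the Honda law $\Gamma$ of height $m(p-1)$ to $\lambda^{-1}\Gamma(\lambda x,\lambda y)$. Its special fibre is additive. It has the automorphism
$$\lambda^{-1}\zeta(\lambda x)=x+a\lambda^{p^m-1}x^{p^m}+\cdots.$$
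Let $C$ be the schematic closure of the resulting generic subgroup $C_p$. Its coordinate ring is the subalgebra of $\operatorname{Map}(C_p,\mathcal O)$ generated by the coefficient functions, so $C$ is finite flat of order $p$.

The special fibre of $C$ is a subgroup of $G$. It is $\alpha_p$, because $G(\overline{\mathbb F}_p)$ is torsion-free. The coordinates $\xi_i$ with $i<m$ vanish on it. The augmentation ideal of $C$ lies in $\lambda^{p^m-1}\operatorname{Map}(C_p,\mathcal O)$, so the coefficient of $x^{p^m}$ is not divisible by $\lambda$ in $\mathcal O(C)$. Hence $\xi_m\ne0$ on the special fibre, and $\mathbf c_m\rightsquigarrow\mathbf b_m$. ∎

Three families of objects rule out all other specializations.

**Lemma 6.2.** For each finite $n\ge0$ there is $M_n\in\mathcal K$ with $t(M_n)=a(M_n)=n$.

*Proof.* By [HS] there is a sequence of generalized Moore spectra, starting with the sphere, in which each is the cofibre of a self-map of the previous one inducing a power of the next $v_i$ on $BP_*$.

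Suppose the $n$-th spectrum lifts to $M_n$, with $BPGL_{*,*}M_n=BP_*[\tau]/(v_0^{i_0},\dots,v_{n-1}^{i_{n-1}})$. Then $\mathcal FM_n$ is a comodule, so it has no negative self-extensions. By (M1) and (M2), the map
$$\pi_{2w,w}\operatorname{End}M_n\to\pi_{2w}\operatorname{End}(\operatorname{Re}M_n)$$
is surjective. Lift the next self-map. The lift induces the same power of $v_n$, because $BPGL_{*,*}M_n$ has no $\tau$-torsion. Let $M_{n+1}$ be its cofibre. ∎

Let $V_n=\widetilde{BP}_*(\mathbb{CP}^{p^n})$. As a bundle on $\mathcal M$, it is dual to $(x)/(x^{p^n+1})$. The image of $D$ in $GL(V_n)$ is $D_n$, and it lies in the $n$-th Frobenius kernel. So $\operatorname{St}_n(V_n)$ is free over $D_n$.

Let $Y_n\subset\mathcal X$ be the zero set of the image of $H^{>0}(D_n)$. Then $\bigcap Y_n=\{\mathbf a_\infty\}$, and every nonempty finitely defined closed set contains some $Y_n$.

**Lemma 6.3.** For each $n\ge0$ there is $X_n\in\mathcal K$ whose support consists of all the $\mathbf t_i$, all the $\mathbf a_i$, the $\mathbf c_m$ with $m>n$, and $Y_n$. Moreover, $\mathbf b_m\notin Y_n$ for $m\le n$.

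*Proof.* We use a version of J. Smith's construction [HS]. Take $X_0=S$. For $n\geq1$, lift the idempotent defining $\operatorname{St}_n$ to $e\in\mathbb Z_p[\Sigma_k]$, and put $X_n=e(\mathbb P^{p^n})^{\wedge k}$.

Its realization has nonzero rational homology, so its support contains all the $\mathbf t_i$ and $\mathbf a_i$. The representation $\Phi_\infty X_n$ is inflated from a nonzero free $D_n$-module. So $Y(X_n)=Y_n$, and $\mathbf b_m\notin Y_n$ for $m\le n$. By Lemma 6.1, $\mathbf c_m$ is not in the support for $m\le n$. For $m>n$, the group $C_p$ acts trivially on $V_n$, so $\mathbf c_m$ is in the support. ∎

**Lemma 6.4.** There are objects $W_n\in\mathcal K$, each supported at every $\mathbf c_m$, such that
$$\bigcap_nY(W_n)\subset\{\mathbf b_j:j\ge1\}\cup\{\mathbf a_\infty\}.$$

*Proof.* Put $Q=\operatorname{St}_n(V_n/p)$ and $W_n=Q\oplus\Gamma^pQ$, where $\Gamma^p$ is the divided power functor. This graded comodule is finite free over $BP_*/p$, so it is filtered by shifts of $BP_*/p$. It therefore defines an object of $\mathcal K_1$. By Lemma 5.3 we may compute its support there.

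Consider the fibre at $\mathbf c_m$. If $Q$ is not free over $C_p$, we are done. If $Q$ is free, then $\Gamma^pQ$ is a permutation module with a fixed basis element, given by an orbit of basis elements of $Q$. So it is not free. In both cases $\mathbf c_m\in\operatorname{supp}W_n$.

Now consider the fibre at infinite height. Write $H=D_n$, and let $H_{(1)}$ be its Frobenius kernel. Since $Q$ is a sum of copies of $\mathcal O(H)$, the module $W_n$ is a sum of free modules and copies of the local Artin algebra
$$A=\Gamma^p\mathcal O(H)=(\mathcal O(H)^{\otimes p})^{\Sigma_p}.$$
Multiplication $A\to\mathcal O(H)$ is an equivariant algebra map. It kills the orbit sum of each non-diagonal tensor of basis elements, because the orbit has size divisible by $p$. So its image is $\mathcal O(H)^p=\mathcal O(H/H_{(1)})$.

The powers of its kernel give a finite filtration of $A$ whose layers are equivariant $\mathcal O(H/H_{(1)})$-modules. Hence every class of $H^*(H)$ that vanishes on $H_{(1)}$ acts nilpotently on $W_n$.

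So a prime in $\bigcap Y(W_n)$ contains the kernel of $H^*(D)\to H^*(G_{(1)})$. This map is integral, by (T4). The prime therefore lifts to a homogeneous prime of $H^*(G_{(1)})$. Modulo nilpotents this ring is polynomial, with one generator for each factor of $\prod\alpha_p$. Each of its homogeneous primes, other than the maximal one, comes from a subgroup $\alpha_p$ over an extension field. We saw above that these subgroups give the points $\mathbf b_j$. ∎

*Proof of Theorem B.* The table is complete by Corollary 5.2. The $B_n$ separate points of different heights, and $X_m$ separates $\mathbf c_m$ from $\mathbf a_{m(p-1)}$. The $M_n$ separate the $\mathbf t_i$, and Corollary 5.4 separates the points of $\mathcal X$.

Lemma 6.1 shows that the closures contain the stated sets. For the reverse inclusions, note that for finite $n$
$$\overline{\{\mathbf t_n\}}\subset\operatorname{supp}M_n\cap\bigcap_l\operatorname{supp}X_l,$$
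$$\overline{\{\mathbf c_m\}}\subset\operatorname{supp}B_{m(p-1)}\cap\operatorname{supp}X_{m-1}\cap\bigcap_l\operatorname{supp}W_l.$$
Intersecting the first set with $\operatorname{supp}B_0$ handles $\mathbf a_n$. Intersecting over all $n$ handles $\mathbf t_\infty$. This proves (1).

Let $X\ne0$. Its support contains $\mathbf a_\infty$, so $Y(X)\supset Y_n$ for some $n$. Thus $X_n\in\langle X\rangle$ in $\mathcal K_\infty$, and hence in some $\mathcal K_l$. So $\operatorname{supp}X$ contains all but finitely many of the $\mathbf a_i$ and $\mathbf c_m$. In particular $a(X)$ and $c(X)$ are finite. By (1),
$$\operatorname{supp}X=\{\mathbf t_i:i\ge t\}\cup\{\mathbf a_i:i\ge a\}\cup\{\mathbf c_m:m\ge c\}\cup Y,\tag{$*$}$$
where the first set is read as empty if $t=\infty$. This proves (2), and the necessity of the conditions in (3).

Conversely, those conditions make the set $(*)$ closed under specialization. By (T1) it remains to show that it is constructible.

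For finite $t$, its first part is $\operatorname{supp}M_t\setminus\operatorname{supp}B_0$. The rest differs from the support of an object given by Corollary 5.4 in only finitely many points $\mathbf a_i$ and $\mathbf c_m$ of finite height. Each of these points is constructible, being cut out by the supports of the $B_n$ and $X_n$. ∎

## 7. Periodicity and the stable stems

In this section, a *power* means a $p^j$-th power. We use the following elementary fact [HS]: commuting elements whose difference is nilpotent and $p$-power torsion have a common power. The combination of (T5) with descent of such powers also appears, for equivariant spectra, in [BHLM].

**Lemma 7.1.** Work in $\mathcal K$ or in $\mathcal K_1$, and let $B=B_n$ with $1\le n<\infty$. Let $R$ be an $\mathbb E_2$-algebra, and let $y\in\pi_{*,*}(B\otimes R)$ lie in an even stem. Let $Z$ be an object with
$$\operatorname{supp}R\subset\operatorname{supp}B\cup\operatorname{supp}Z.$$
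Suppose that, for every $\mathbb E_2$-algebra $R'\in\langle Z\rangle$, a power of $y$ lifts from $B\otimes R\otimes R'$ to $R\otimes R'$. Then a power of $y$ lifts to $R$.

The hypothesis on lifting holds if $y$ is nilpotent in $\pi_{*,*}(B\otimes R\otimes Z\otimes Z^\vee)$.

*Proof.* Let $\iota:I\to\mathbf 1$ be the fibre of $\mathbf 1\to B$, and write $\kappa=\kappa_Z:I'\to\mathbf 1$. The map $\iota\otimes\kappa$ vanishes on $B$ and on $Z$. So $\iota^{\otimes N}\otimes\kappa^{\otimes N}\otimes R=0$ for some $N\ge3$.

Put $R'=\mathbf 1/\kappa^N$, which is an $\mathbb E_2$-algebra by (T5). Put $C=\mathbf 1/\iota^{N+1}=\operatorname{Tot}_N(B^{\otimes\bullet+1})$, which is a commutative algebra.

By Lemma 5.3(2), the two images of $y$ in $\pi_{*,*}(B\otimes B\otimes R)$ have a common power. So a power of $y$ is a $d_1$-cycle in the $B$-based Adams spectral sequence of $R$. By the Leibniz rule, a further power lifts to a class $\tilde y\in\pi_{*,*}(C\otimes R)$.

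Two lifts of a class from $B\otimes R\otimes R'$ to $C\otimes R\otimes R'$ differ by a nilpotent $p$-power torsion element. So, after replacing $\tilde y$ by a power, its image in $C\otimes R\otimes R'$ comes from $R\otimes R'$.

The boundary of $\tilde y$ in $\pi_{*,*}(I^{\otimes N+1}\otimes R)$ therefore vanishes after tensoring with $R'$. So it lifts to $I^{\otimes N+1}\otimes I'^{\otimes N}\otimes R$. By the choice of $N$, its image in $\pi_{*,*}(I\otimes R)$ is zero. That image is the obstruction to lifting the corresponding power of $y$ to $R$.

For the last statement, $(B\otimes R)[y^{-1}]$ annihilates $Z$, and hence every $R'\in\langle Z\rangle$. So a power of $y$ is zero in $B\otimes R\otimes R'$. ∎

**Lemma 7.2.** Let $R\in\mathcal K$ be an $\mathbb E_2$-algebra, and let $y\in\pi_{u-s,u/2}(B_1\otimes R)$ with $s>0$ even. Suppose that $\Phi_\infty y$ is the image of a class in $H^s(D)$. Then a power of $y$ lifts to $R$.

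*Proof.* The class in $H^s(D)$ comes from some $D_l$, so it acts nilpotently on $\Phi_\infty X_l$. By Corollary 4.2 and compactness, $y$ is nilpotent in $\pi_{*,*}(B_n\otimes R\otimes X_l\otimes X_l^\vee)$ for some $n$.

Put $Z=X_l\otimes X_n$. For $1\le i<n$, the object $\Phi_iZ$ is perfect, by Lemma 6.3. So $\Phi_i(R\otimes Z\otimes Z^\vee)$ has bounded group cohomology, and $y$ is nilpotent there because $s>0$. By Lemma 5.1, $y$ is nilpotent in $\pi_{*,*}(B_1\otimes R\otimes Z\otimes Z^\vee)$.

The supports of $B_1$ and $Z$ cover $\operatorname{Spc}\mathcal K$, so Lemma 7.1 applies. ∎

*Proof of Theorem C.* Assume (2). Then the image of $y^q$ in $H^*(D;\operatorname{End}\Phi_\infty X)$ is invariant. Since $\mathcal H/J(X)\otimes P$ is reduced, (1) follows.

Assume (1). We may suppose that $X\ne0$ and that $s$ is even. Take an $\mathbb E_{p+1}$-algebra $R$ for $X$ as in (T5). Since $X\to R\otimes X$ splits, it suffices to lift a power of $y$ to $\pi_{*,*}R$. By Lemma 7.2 it suffices to lift a power to $B_1\otimes R$.

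A power of $y$ is invariant in $H^*(D;\Phi_\infty R)$. By Proposition 4.4, a further power lifts to $B_n\otimes R$ for all large $n$. We apply Lemma 7.1 in $\mathcal K_1$. Put $c=c(X)$.

*Case 1: $y$ vanishes at $\mathbf b_c$.* By Theorem B there is an object $Z$ with invariants $(0,0,c,\,Y(X)\cap\{y=0\})$. The supports of $Z$ and $B_n$ cover that of $R$. The class $y$ acts nilpotently on $\Phi_\infty Z$. By Corollary 4.2 and compactness, its lift is nilpotent in $\pi_{*,*}(B_n\otimes R\otimes Z\otimes Z^\vee)$ for large $n$. So Lemma 7.1 applies.

*Case 2: $y$ does not vanish at $\mathbf b_c$.* Since $y$ is invariant modulo $J(X)\subset\mathbf b_c$, it is non-nilpotent on the subgroup $\{x+\epsilon x^{p^c}\}$. This forces $u=\sigma s$, where $\sigma=p(p^c-1)$. Take $Z=B_1\otimes X_{c-1}$. Again the supports of $Z$ and $B_n$ cover that of $B_1\otimes R$.

The $P$-comodule of $X_{c-1}$ is free over $D_{c-1}$. So its Margolis homology vanishes for all $P^j_i$ with $j<i<c$. Every other $P^j_i$ with $j<i$ has slope $p|P^j_i|/2\ge\sigma$. By the vanishing line theorem of [MW], its cohomology vanishes in bidegrees $(s',u')$ with $u'<\sigma s'-d$, for some $d$.

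Filtering by powers of $(v_1,v_2,\dots)$ gives the same vanishing line for $Z$. So every object of $\langle Z\rangle\subset\mathcal K_1$ has such a line, with its own constant $d$.

Let $A\in\langle Z\rangle$ be an $\mathbb E_2$-algebra. Consider a class of $B_{i+1}\otimes_{B_1}A$ in bidegree $(s',\sigma s')$, where $i\ge1$ and $s'$ is even. For any $N$, a power of this class lifts to $(B_i/v_i^N)\otimes_{B_1}A$, by the Leibniz rule in the $v_i$-Bockstein spectral sequence.

If that power has bidegree $(s'',\sigma s'')$, the obstruction to lifting it to $B_i\otimes_{B_1}A$ has bidegree $(s''+1,\sigma s''-N|v_i|)$. For large $N$ this is in the vanishing region, whatever $s''$ is. Descending on $i$ from $n-1$ to $1$ verifies the hypothesis of Lemma 7.1. ∎

*Proof of Theorem D.* (1) An element of a positive stem has nilpotent realization, by Nishida's theorem. If it also vanishes modulo $\tau$, it is nilpotent by Lemma 5.1.

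Let $y\in\operatorname{Ext}^{s,u}$ with $s>0$. After taking a power, either $y=0$ or $s$ is even. By Lemma 7.2, a power of $y$ agrees modulo $p$ with the image of a class in $\pi_{*,*}S$. Since $\operatorname{Ext}^{>0,*}$ is $p$-power torsion, the difference is torsion and nilpotent. So a further power of $y$ is in the image.

The $F$-surjectivity onto $(\mathcal H^{>0,*})^G$ is Theorem C for $X=S$.

(2) By (1) it suffices to treat $y\in\operatorname{Ext}^{>0,*}$. Its image under $\Phi_n$ vanishes for degree reasons unless $n=\infty$ or $n=m(p-1)$ with $m\geq1$. In the latter case the image is nilpotent exactly when $\mathbf c_m\in\operatorname{supp}(B_0/y)$. Since $\mathbf c_1\rightsquigarrow\mathbf c_m$, it is enough to test $m=1$. Now apply Corollary 4.2 and Lemma 5.1, as in the proof of Theorem A.

(3) At $p=2$, the functor $\Phi_1$ gives a map
$$\operatorname{Ext}\to H^*(C_2;\mathbb F_2[v_1^{\pm1}])=\mathbb F_2[\alpha_1,v_1^{\pm1}].$$
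The group $\operatorname{Ext}^{s,u}$ vanishes for $u<2s$, and it is generated by $\alpha_1^s$ for $u=2s$. So we obtain a map to the stated fibre product. Its homogeneous kernel elements are nilpotent by (2).

By (1), a power of any homogeneous element of the fibre product agrees, modulo the image, with zero or with a pair $(0,\alpha_1^iv_1^j)$ in which $i,j>0$. The class $\overline\alpha_{2j+1}$ is represented modulo $2$ by $v_1^{2j}[t_1]$. So the square of this pair is the image of $\alpha_1^{2i-1}\overline\alpha_{2j+1}$. ∎

## References

- [AM] M. Andrews, H. Miller, *Inverting the Hopf map*, J. Topol. 10 (2017).
- [An] M. Andrews, *New families in the homotopy of the motivic sphere spectrum*, Proc. AMS 146 (2018).
- [Ba1] P. Balmer, *The spectrum of prime ideals in tensor triangulated categories*, J. Reine Angew. Math. 588 (2005).
- [Ba2] P. Balmer, *Spectra, spectra, spectra*, Algebr. Geom. Topol. 10 (2010).
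- [Ba3] P. Balmer, *On the surjectivity of the map of spectra associated to a tensor-triangulated functor*, Bull. LMS 50 (2018).
- [BH] T. Bachmann, M. Hopkins, *η-periodic motivic stable homotopy theory over fields*, arXiv:2005.06778.
- [BHLM] R. Burklund, M. Hausmann, I. Levy, L. Meier, *Periodicity in G-spectra*, arXiv:2612.04707.
- [BIKP] D. Benson, S. Iyengar, H. Krause, J. Pevtsova, *Stratification for module categories of finite group schemes*, J. AMS 31 (2018).
- [Bu] R. Burklund, *Multiplicative structures on Moore spectra*, arXiv:2203.14787.
- [DG] M. Demazure, P. Gabriel, *Groupes algébriques*, 1970.
- [DHS] E. Devinatz, M. Hopkins, J. Smith, *Nilpotence and stable homotopy theory I*, Ann. Math. 128 (1988).
- [DI] D. Dugger, D. Isaksen, *The motivic Adams spectral sequence*, Geom. Topol. 14 (2010).
- [Dr] V. Drinfeld, *Elliptic modules*, Mat. Sb. 94 (1974).
- [FP] E. Friedlander, J. Pevtsova, *Π-supports for modules for finite group schemes*, Duke Math. J. 139 (2007).
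- [FS] E. Friedlander, A. Suslin, *Cohomology of finite group schemes over a field*, Invent. Math. 127 (1997).
- [Ga] M. Gallauer, *Tensor triangular geometry of filtered modules*, Algebra Number Theory 12 (2018).
- [Gh] B. Gheorghe, *Exotic motivic periodicities*, preprint, 2017.
- [GWX] B. Gheorghe, G. Wang, Z. Xu, *The special fiber of the motivic deformation of the stable homotopy category is algebraic*, Acta Math. 226 (2021).
- [HKO] P. Hu, I. Kriz, K. Ormsby, *Remarks on motivic homotopy theory over algebraically closed fields*, J. K-Theory 7 (2011).
- [Ho] J. Hornbostel, *Some comments on motivic nilpotence*, arXiv:1511.07292.
- [HPS] M. Hopkins, J. Palmieri, J. Smith, *Vanishing lines in generalized Adams spectral sequences are generic*, Geom. Topol. 3 (1999).
- [HS] M. Hopkins, J. Smith, *Nilpotence and stable homotopy theory II*, Ann. Math. 148 (1998).
- [Ja] J. Jantzen, *Representations of algebraic groups*, 2nd ed., 2003.
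- [Jo] R. Joachimi, *Thick ideals in equivariant and motivic stable homotopy categories*, thesis, Wuppertal.
- [Kr] A. Krause, *Periodicity in motivic homotopy theory and over $BP_*BP$*, thesis, Bonn, 2018.
- [Li] C. Litterell, *Tensor triangular geometry of modules over the mod 2 Steenrod algebra*, arXiv:2409.10731.
- [Ma] O. Mathieu, *Tilting modules and their applications*, Adv. Stud. Pure Math. 26 (2000).
- [May] J. P. May, *A general algebraic approach to Steenrod operations*, Lecture Notes in Math. 168 (1970).
- [Mo] J. Morris, *Periodic phenomena in stable motivic homotopy theory*, arXiv:2607.18165.
- [MW] H. Miller, C. Wilkerson, *Vanishing lines for modules over the Steenrod algebra*, J. Pure Appl. Algebra 22 (1981).
- [Pa1] J. Palmieri, *Quillen stratification for the Steenrod algebra*, Ann. Math. 149 (1999).
- [Pa2] J. Palmieri, *Stable homotopy over the Steenrod algebra*, Mem. AMS 151 (2001).
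- [Pa3] J. Palmieri, *Toward Quillen stratification for the odd primary Steenrod algebra*, arXiv:2611.04013.
- [Ps] P. Pstrągowski, *Synthetic spectra and the cellular motivic category*, Invent. Math. 232 (2023).
- [SFB] A. Suslin, E. Friedlander, C. Bendel, *Support varieties for infinitesimal group schemes*, J. AMS 10 (1997).
- [St] S.-T. Stahn, *Periodic self maps and thick ideals in the stable motivic homotopy category over ℂ at odd primes*, arXiv:2101.09229.
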